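\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\sA}{\mathscr A}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[The $p$-adic Gross--Zagier formula for all refinements]{The $p$-adic Gross--Zagier formula for all refinements at split, inert and ramified primes}
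\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of even weight on $\Gamma_0(N)$, let $K$ be an imaginary quadratic field of odd discriminant in which the primes dividing $N$ split, and let $p\nmid N$ be an odd prime. We prove the $p$-adic Gross--Zagier formula for each $p$-stabilization of $f$, with no condition on the slope, on the Galois image, or on the decomposition of $p$ in $K$. The $\theta$-critical stabilizations are included: for them the height degenerates to the square of a Bloch--Kato logarithm. No earlier $p$-adic Gross--Zagier formula is used in the proof.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is an odd prime and $N\ge1$ is prime to $p$. We identify $\CC$ with $\CC_p$ by a fixed field isomorphism, which lets us dispense with periods.

Let $f\in S_k(\Gamma_0(N))$ be a normalized newform of weight $k=2r\geq 2$. Let $\lambda,\lambda'$ be the roots of $X^2-a_p(f)X+p^{k-1}$, in either order, and put
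\[
f^\lambda=f(z)-\lambda'f(pz),\qquad \xi=p^{r-1}/\lambda .
\]
The form $f^\lambda$ is \emph{$\theta$-critical} if it is the image under $(q\,d/dq)^{k-1}$ of an overconvergent form of weight $2-k$.

Let $V_f$ be the self-dual twist of Deligne's representation and let $\DD_f=D_{\rm cris}(V_f)$. We rescale the Frobenius $\varphi$ of $\DD_f$ so that its eigenvalues are $\lambda,\lambda'$. The class $\omega_f$ of $f$ spans $\Fil^0\DD_f$. The line $\DD_f^{\varphi=\lambda}$ is complementary to it exactly when $f^\lambda$ is not $\theta$-critical, and it then defines Nekov\'a\v r's cyclotomic height pairing $h_\lambda$.

Let $K$ be an imaginary quadratic field of odd discriminant $-D$ in which every prime dividing $N$ splits. Write $\epsilon$ for its quadratic character, $2u$ for its number of units, $H$ for its Hilbert class field, and $z_f\in H^1_{\rm f}(K,V_f)$ for the class of the Heegner cycle. Cycles, heights and their signs are normalized in \S\ref{ss:cycles}. For a newform $g$ of weight $\kappa$ and level $N$ we set
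\[
L^*(g,\psi,s)=(2\pi)^{-s}\Gamma(s)L(g\otimes\psi,s),\qquad
\langle g,g\rangle=\int_{\Gamma_0(N)\backslash\mathfrak H}|g|^2y^{\kappa-2}\,dx\,dy .
\]

\subsection{Results}
Suppose first that $f^\lambda$ is not $\theta$-critical. Let $L_{p,\lambda}(f,\psi,s)$ be the $p$-adic $L$-function of Amice--V\'elu, Vi\v sik and Pollack--Stevens, normalized to interpolate $L^*(f,\psi,s)$ (see \S\ref{ss:symbols}). Put
\[
L_{p,\lambda}(f_{/K},s)=\frac{\sqrt D}{2^{k-1}\langle f,f\rangle}\,L_{p,\lambda}(f,1,s)\,L_{p,\lambda}(f,\epsilon,s).
\]
In the setting of B\"uy\"ukboduk--Pollack--Sasaki this is their $L^{\rm Kob}_{p,\lambda}$, up to a factor equal to $1$ at $s=r$ \cite[Cor.~4.3.6]{BPS}.

\begin{theorem}\label{thm:A}
If $f^\lambda$ is not $\theta$-critical, then
\[
\frac{d}{ds}L_{p,\lambda}(f_{/K},s)\Big|_{s=r}
=\prod_{\mathfrak p\mid p}\bigl(1-\xi^{\deg\mathfrak p}\bigr)^2\cdot\frac{h_{\lambda,K}(z_f,z_f)}{u^2(4D)^{r-1}} .
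\]
Here $\lambda$ may have any slope, and $p$ may be split, inert or ramified in $K$.
\end{theorem}

\begin{remark}
For split $p$ the formula is due to Perrin-Riou \cite{PR87} and Nekov\'a\v r \cite{Nek95} when $\lambda$ is a unit, and to Kobayashi \cite{Kob} for non-ordinary forms of weight two. Disegni \cite{Dis22,Dis23} treats the ordinary refinement in much greater generality, including non-split $p$.

The main theorem of \cite{BPS} is the case of Theorem~\ref{thm:A} in which $\lambda$ has slope $k-1$, $p$ splits, $N\geq3$ and $D>3$. It is deduced there from a formula in small slope announced by Kobayashi \cite[Thm.~5.1.1]{BPS}, which is also a case of Theorem~\ref{thm:A}.

B\"uy\"ukboduk and Neamti \cite{BN} recently proved the formula for split $p\nmid 6[H:K]$ and slope less than $k-1$. They assume that the Galois image is big, and they determine the constant under a non-vanishing hypothesis. They also cover generalized Heegner cycles and some $p$-new forms, which we do not.
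\end{remark}

\subsubsection{The $\theta$-critical case}
Let $[\ ,\ ]$ be the Poincar\'e pairing on $\DD_f$, and put $\log z=[\omega_f,\log_{\rm BK}z]$ for a crystalline class $z$. If $[\omega_f,\eta]=1$, let $h_\eta$ be the height defined by the line through $\eta$. As in \cite{PR93}, $h_\eta$ extends to a linear function of $\eta\in\DD_f$. In \S\ref{ss:symbols} we attach a function $L_{p,\eta}(f,\psi,s)$ to each non-zero $\eta\in\DD_f^{\varphi=\lambda}$. It is $L_{p,\lambda}$ when $[\omega_f,\eta]=1$. When $f^\lambda$ is $\theta$-critical, it is Bella\"iche's critical $p$-adic $L$-function \cite{Bel12}, whose scalar ambiguity is fixed by $\eta$.

For a character $\chi$ of the class group, let $z_\chi\in H^1_{\rm f}(H,V_f)$ be the $\chi$-twisted trace of the Heegner cycle, so that $z_1=z_f$.

\begin{theorem}\label{thm:B}
Write $\epsilon=\psi_1\psi_2$ with $\psi_1,\psi_2$ quadratic or trivial characters of coprime conductors, ordered so that $f\otimes\psi_1$ has root number $-1$. Let $\chi$ be the associated genus character. For every $\lambda$ and every non-zero $\eta\in\DD_f^{\varphi=\lambda}$,
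\[
L_{p,\eta}'(f,\psi_1,r)\cdot\frac{\sqrt D\,L^*(f,\psi_2,r)}{2^{k-1}\langle f,f\rangle}
=(1-\psi_1(p)\xi)^2\,\frac{h_{\eta,K}(z_\chi,z_\chi)}{u^2(4D)^{r-1}} .
\]
If $f^\lambda$ is $\theta$-critical, one may take $\eta=\omega_f$, and then $h_{\eta,K}(z_\chi,z_\chi)=2(\log z_\chi)^2$.
\end{theorem}

The last assertion is a formula of the kind that Rubin \cite{Rub} found for Katz's $p$-adic $L$-function; see \cite{LVW} for more general Hecke characters. Here $f$ is not assumed to have complex multiplication.

\subsubsection{Class group characters}
Both theorems come from a formula valid for every $\chi$. Put
\[
\cV_\chi(X)=\prod_{\mathfrak p\mid p}\bigl(1-\chi(\mathfrak p)X^{\deg\mathfrak p}\bigr).
\]
Call $t$ \emph{admissible} if it is a positive multiple of $8(p-1)$ and is $p$-adically small enough. For such $t$, the points of weight $k+t$ near $f^\lambda$ on the eigencurve are stabilizations $g^{\lambda_g}$ of the newforms $g$ in a finite set $\mathcal C_t$. With $\xi_g=p^{r-1}/\lambda_g$, set
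\begin{gather*}
\Lambda(g,\chi)=\frac{\sqrt D\;\Gamma(r)^2\,L(g_{/K},\chi,r)}{2^{k+t-1}(2\pi)^{2r}\langle g,g\rangle},\\
\mathcal L(g,\chi)=\frac{\cV_\chi(\xi_g)\,\cV_\chi(p^t\xi_g)}{(1-p^t\xi_g^2)(1-p^{t+1}\xi_g^2)}\,\Lambda(g,\chi).
\end{gather*}
Lemma~\ref{lem:tau} attaches to $\eta$ a germ $\tau_\eta$ of a function on the eigencurve, well defined modulo $t$.

\begin{theorem}\label{thm:C}
For every $\lambda$, every non-zero $\eta\in\DD_f^{\varphi=\lambda}$ and every $\chi$, as $t$ tends $p$-adically to $0$ through admissible values,
\[
\lim\ -\frac2t\sum_{g\in\mathcal C_t}\tau_\eta(g)\,\mathcal L(g,\chi)
=\frac{\cV_\chi(\xi)^2}{1-\xi^2}\cdot\frac{h_{\eta,K}(z_\chi,z_{\chi^{-1}})}{u^2(4D)^{r-1}} .
\]
\end{theorem}

\begin{remark}
Suppose that $\lambda\ne\lambda'$ and $[\omega_f,\eta]=1$. Then $\mathcal C_t$ consists of one form $g$, and $\tau_\eta=1-p\xi^2$. Let $L_p(t,s)$ be an analytic function near $(0,r)$ which equals $\mathcal L(g,\chi)$ at $(t,r)$ and vanishes on the central line $s=r+t/2$. The two-variable Rankin--Selberg $p$-adic $L$-function (see \cite{Loe}), suitably normalized, has these properties. The limit above is then $(1-p\xi^2)\,\partial_sL_p(0,r)$. So Theorem~\ref{thm:C} is the $\chi$-twisted form of Theorem~\ref{thm:A}.
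\end{remark}

The next statement extends to higher weight the formula of Perrin-Riou behind \cite[Thm.~1.1.4]{BPS}.

\begin{corollary}\label{cor:D}
Suppose that $f$ has root number $-1$, that the two Hecke roots $\alpha,\beta$ are distinct, and that neither stabilization is $\theta$-critical. Normalize $\eta_\lambda\in\DD_f^{\varphi=\lambda}$ by $[\omega_f,\eta_\lambda]=1$. Then
\[
\left(\frac{L'_{p,\alpha}(f,1,r)}{(1-p^{r-1}/\alpha)^2}-\frac{L'_{p,\beta}(f,1,r)}{(1-p^{r-1}/\beta)^2}\right)
\frac{\sqrt D\,L^*(f,\epsilon,r)}{2^{k}\langle f,f\rangle}
=\frac{[\eta_\alpha,\eta_\beta]\,(\log z_f)^2}{u^2(4D)^{r-1}} .
\]
\end{corollary}

We keep three standing assumptions of \cite{BPS}: $p\nmid 2N$, $D$ odd, and the Heegner hypothesis.

We end the introduction by describing the proof. Following \cite{GZ,PR87}, we compare an analytic kernel with a generating series of heights. The difficulty has always been the local height at $p$. It is a value of a primitive of a meromorphic modular form. Rather than estimate it, we note that $U_p$ acts compactly on a space of such primitives, whether or not $p$ splits. The series $\sum_\nu h_p(a,T_{p^\nu}b)Z^\nu$ therefore continues meromorphically to $\CC_p$, and we can compute its polar part at $Z=1/\lambda$ exactly (Proposition~\ref{prop:key}). The slope plays no role in this.

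On the analytic side we differentiate in the weight rather than in $s$, as Greenberg and Stevens did \cite{GS}. The kernel then becomes an overconvergent form, by the mechanism used by Darmon, Pozzi and Vonk \cite{DPV}.

\section{Notation and set-up}

Put $\rho=r-1$, and let $\log_p$ be the branch with $\log_pp=0$. Galois representations have coefficients in a large finite extension of $\QQ_p$, and all pairings are extended $\CC_p$-linearly. We often use Deligne's theorem that $\lambda$ has complex absolute value $p^{r-1/2}$. In particular, $\xi$ is not a root of unity.

\subsection{Modular curves and Hecke correspondences}
Let $Y=Y_0(N)$. When a fine moduli scheme is needed, we add an auxiliary full level structure prime to the residue characteristic in question, pull back, take invariants, and divide pairings by the degree.

Let $(\cH,\nabla)$ be $\operatorname{Sym}^{2\rho}$ of the relative de Rham cohomology of the universal elliptic curve. Forms of weight $k$ are sections of $\underline\omega^k=\Fil^{2\rho}\cH\otimes\Omega^1(\log{\rm cusps})$. For $(m,N)=1$, the operator $T_m$ acts on sections of $\cH$ and of $\cH\otimes\Omega^1$ by $(T_mG)(x)=\sum\pi^*G(x')$, summed over the isogenies $\pi:x\to x'$ of degree $m$. It commutes with $\nabla$.

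For small $\varepsilon>0$, let $\mathcal W_\varepsilon\subset X_0(N)$ be the locus of Hodge height at most $\varepsilon$. There $T_p=U+\mathsf F$, where $\mathsf F$ is the term given by the canonical subgroup, and $U\mathsf F=p^{k-1}$.

\subsection{Overconvergent forms}\label{ss:oc}
If $U$ is a compact operator, then $(1-UZ)^{-1}$ is meromorphic in $Z\in\CC_p$ \cite{Ser}. For $\mu\ne0$, let $e_\mu$ be the projector onto the generalized $\mu$-eigenspace, and write $\res_\mu F=-\operatorname{Res}_{Z=1/\mu}F(Z)\,dZ/Z$. If the rational function $R$ is regular at $1/\mu$, then
\begin{equation}\label{eq:res}
\res_\mu\bigl(R(Z)(1-UZ)^{-1}\bigr)=R(U^{-1})\,e_\mu .
\end{equation}
For a series $\Phi=\sum b(m)q^m$, put $\Phi(m;Z)=\sum_{\nu\ge0}b(mp^\nu)Z^\nu$. If $\Phi$ is overconvergent and $p\nmid m$, this is $a_1(T_m(1-UZ)^{-1}\Phi)$.

Let $M_k^\dagger$ be the space of overconvergent forms of tame level $N$, and let $\DD\supset\DD_f$ be the parabolic de Rham cohomology of $\cH$. Consider the rigid cohomology of $\cH$ on the ordinary locus minus a finite Frobenius-stable set. It is the sum of $\DD$, of Frobenius weight $k-1$, and a part with weights at least $k$. On it $\mathsf F=\varphi$ and $U=p^{k-1}\varphi^{-1}$, so its $\lambda$-part for $U$ lies in $\DD$. By \cite{Col96}, the resulting class map
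\[
\cl:e_\lambda M_k^\dagger\longrightarrow e_\lambda\DD
\]
is onto, and its kernel consists of the forms in the image of $(q\,d/dq)^{k-1}$. Note that $U$ is adjoint to $\varphi$ for $[\ ,\ ]$, and that
\begin{equation}\label{eq:stab}
f^\lambda=\lambda^{-1}(U-\lambda')f=\lambda^{-1}(U-\lambda')e_\lambda f .
\end{equation}
Thus $f^\lambda$ is $\theta$-critical if and only if $\varphi\omega_f=\lambda\omega_f$.

\subsection{The eigencurve at $f^\lambda$}
Let $\cO$ be the ring of germs at $t=0$ of analytic functions of the weight $k+t$. Let $\sA$ be the local ring at $f^\lambda$ of the eigencurve of tame level $N$. It is generated over $\cO$ by $U$ and the $T_\ell$ with $\ell\nmid Np$. Write $e_f$ for the corresponding idempotent, and $\mathscr M^\pm$ for the localizations at $f^\lambda$ of Stevens's modules of families of overconvergent modular symbols. In a finite slope Hecke algebra the $T_\ell$ are Frobenius values of a continuous pseudocharacter, so by Chebotarev's theorem finitely many of them may be omitted from the generators.

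\begin{proposition}[Coleman, Stevens, Bella\"iche]\label{prop:eig}
\leavevmode
\begin{enumerate}
\item The ring $\sA$ is reduced and finite free over $\cO$, and $\sA/t\simeq\CC_p[X]/(X^e)$ for some $e\geq1$. If $f^\lambda$ is $\theta$-critical, then $\sA$ is a discrete valuation ring.
\item The space $e_fM_k^\dagger$ is free of rank one over $\sA/t$, and $\mathscr M^\pm$ is free of rank one over $\sA$. The space $\mathscr M^\pm/t$ maps onto the generalized eigenspace of $f^\lambda$ in classical symbols of that sign. This map is bijective unless $f^\lambda$ is $\theta$-critical.
\item For admissible $t$, the fibre of weight $k+t$ consists of $e$ distinct points. They are stabilizations of newforms of level $N$ with the same Atkin--Lehner sign as $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\lambda\ne\lambda'$ see \cite[\S\S2--4]{Bel12}. The decency hypothesis made there holds for every cuspidal newform: by \emph{loc.\ cit.}\ in the CM case, and by \cite{NT} otherwise.

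If $\lambda=\lambda'$, the slope is $(k-1)/2<k-1$. The generalized eigenspaces in weight $k$ are then classical \cite{Col96,PS}, so they are two-dimensional and cyclic over $\CC_p[U]$. By Nakayama's lemma the corresponding free $\cO$-modules are cyclic over $\cO[U]$. Hence $\sA=\cO[U]$, and they are free of rank one over it. Reducedness and (3) hold as in the first case.
\end{proof}

\begin{lemma}\label{lem:tau}
Let $0\ne\eta\in\DD_f^{\varphi=\lambda}$. There is a unique $\tau_\eta\in\sA/t$ such that
\[
\tau_\eta e_f\,g=[\cl(g),\eta]\,f^\lambda\qquad(g\in e_\lambda M_k^\dagger),
\]
and it spans the socle of $\sA/t$. If $[\omega_f,\eta]=1$, then $\tau_\eta=\lambda^{-1}(U-\lambda')$.
\end{lemma}

\begin{proof}
The functional $g\mapsto[\cl(g),\eta]$ is a Hecke eigenfunctional with the eigenvalues of $f^\lambda$. It is non-zero because $\cl$ is onto. So the right side is a non-zero endomorphism of the free module $e_fM_k^\dagger$, killed by the maximal ideal.

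If $[\omega_f,\eta]=1$, the functional does not vanish on $e_\lambda f$, which therefore generates $e_fM_k^\dagger$. Now use \eqref{eq:stab}.
\end{proof}

\subsection{The coefficients of Gross and Zagier}
For an ideal class $\cA$, let $\theta_\cA=\sum r_\cA(l)q^l$ be its theta series, with $r_\cA(0)=1/2u$. For $d\mid n$, put $\epsilon_\cA(n,d)=0$ if $(d,n/d,D)>1$. Otherwise put
\[
\epsilon_\cA(n,d)=\epsilon_{D_1}(d)\,\epsilon_{D_2}(-Nn/d)\,\chi_{D_1,D_2}(\cA),
\]
where $-D=D_1D_2$ is the factorization into discriminants with $|D_2|=(d,D)$, and $\chi_{D_1,D_2}$ is the genus character. By \cite[IV, \S4]{GZ},
\begin{equation}\label{eq:sym}
\epsilon_\cA(n,n/d)=-\epsilon_\cA(n,d)\qquad\text{whenever } r_\cA(mD-nN)\neq0\text{ for some }m.
\end{equation}
Set
\begin{gather*}
\sigma_{t,\cA}(n)=\sum_{d\mid n}\epsilon_\cA(n,d)d^t,\qquad
\dot\sigma_\cA(n)=\sum_{d\mid n}\epsilon_\cA(n,d)\log_pd,\\
R_t(x,y)=\sum_{i+j=\rho}\binom{\rho+t}{i}\binom{\rho}{j}y^i(-x)^j,
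\end{gather*}
with $\sigma_{t,\cA}(0)=\frac12L(\epsilon,-t)$ and $\dot\sigma_\cA(0)=0$. Fix $\chi$, and define
\begin{equation}\label{eq:Phi}
\Phi_t=\sum_{m\ge0}q^m\sum_\cA\chi(\cA)\sum_{0\le n\le mD/N}r_\cA(mD-nN)\,\sigma_{t,\cA}(n)\,R_t\Bigl(\frac{nN}D,\,m-\frac{nN}D\Bigr).
\end{equation}
Let $\dot\Phi$ be the same series with $\dot\sigma_\cA R_0$ in place of $\sigma_{t,\cA}R_t$. Let $\Phi_t^{[p]}$ and $\dot\Phi^{[p]}$ be the subsums over $n$ prime to $p$.

\section{$p$-adic heights of Heegner cycles}

\subsection{Cycles and height pairings}\label{ss:cycles}
Let $\cF$ be the $p$-adic \'etale counterpart of $\cH$, twisted by $\QQ_p(\rho)$. Its fibre at an elliptic curve $E$ is Scholl's summand of $H^{2\rho}(E^{2\rho})(\rho)$. We give it $(-1)^\rho$ times the cup product. Put $V=H^1(X_0(N)_{\overline\QQ},j_*\cF(1))$, with its Poincar\'e pairing. Then $D_{\rm cris}(V)=\DD$, and $V_f$ is the $f$-part of $V$.

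If $x\in Y$ has CM by $K$, let $c_x\in\cF_x$ be the projection of the $\rho$-th power of the graph of $\sqrt{-D}$. We use the same letter for its de Rham class in $\Fil^\rho\cH_x$. The middle K\"unneth component of the graph has square $-2D$, and symmetrizing its $\rho$-th power multiplies the square by $2^\rho/\binom{2\rho}\rho$. Hence
\begin{equation}\label{eq:norm}
\langle c_x,c_x\rangle=(4D)^\rho\Big/\binom{2\rho}{\rho}.
\end{equation}

A \emph{cycle} is a finite sum $a=\sum a_x[x]$ with $a_x$ a multiple of $c_x$. The transpose of $T_m$ acts on cycles by $T_m(c_x[x])=m^\rho\sum c_{x'}[x']$. When $k=2$, we subtract $\deg(a)\,\infty$ before taking Abel--Jacobi classes or heights.

Fix a Heegner point $x_1\in Y(H)$, with conjugates $x_\cA$, and put $P_\cA=c_{x_\cA}[x_\cA]$. Then $z_\chi$ is the $f$-part of the Abel--Jacobi class of $\sum\chi^{-1}(\cA)P_\cA$.

Let $W$ be a Hecke-stable complement of $\Fil^0\DD$. Over a number field $F$ we use the idele class character with $\ell_v=\log_p\circ N_{F_v/\QQ_p}$ for $v\mid p$ and $\ell_v=\log_p|\cdot|_v$ for $v\nmid p$. Let $h_{W,F}$ be the resulting height \cite{Nek93}. For classes over $H$ we put $h_{W,K}=h_{W,H}/[H:K]$.

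If $a$ and $b$ have disjoint supports, then $h_{W,H}(a,b)=\sum_vh_v(a,b)$ (\cite[\S4]{Nek93}, \cite[II.1]{Nek95}). The local terms are attached to the mixed extension, with graded pieces $\QQ_p(1),V,\QQ_p$, which $a$ and $b$ cut out of
\[
H^1\bigl(X_0(N)_{\overline\QQ}-|a|\ \text{rel}\ |b|,\ j_*\cF(1)\bigr).
\]
We take the sign convention that gives $h_v(\operatorname{div}g,b)=\ell_v(g(b))$ for constant coefficients, as for the N\'eron--Tate height in \cite{GZ}. Write $h_p=\sum_{v\mid p}h_v$ and $h^{(p)}=\sum_{v\nmid p}h_v$.

The standard formula for a change of splitting (\cite{PR93}; see also \cite{AKS}) says that $h_\eta$ is affine on the line $[\omega_f,\eta]=1$, and that its linear extension satisfies
\begin{equation}\label{eq:loglog}
h_{\omega_f,F}(z,z')=\pm\sum_{\iota:F\to\CC_p}\log(\iota z)\log(\iota z').
\end{equation}
Replacing $[\ ,\ ]$ by its negative reverses this sign. We choose $[\ ,\ ]$ so that the sign is $+$.

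\subsection{Local heights away from $p$}

\begin{proposition}[Gross--Zagier, Nekov\'a\v r]\label{prop:away}
Let $q\nmid Np$ be a prime inert in $K$. Let $T=\sum n_mT_m$, where each $m$ is prime to $NDp$ and is exactly divisible by $q$. If $k=2$, assume that $T$ has degree zero. Put $b=\sum\chi(\cA)P_\cA$. Then $TP_1$ and $T_{p^\nu}b$ have disjoint supports, and
\[
h^{(p)}(TP_1,T_{p^\nu}b)=2u^2(4D)^\rho\binom{2\rho}\rho^{-1}\sum_mn_m\,a_{mp^\nu}(\dot\Phi).
\]
\end{proposition}

\begin{proof}
This is the computation of \cite[II.2--II.4]{Nek95}. We recall it to show that it needs no hypothesis at $p$. The supports are disjoint because $mp^\nu$ is not the norm of an ideal.

Let $v\mid\ell\ne p$ and put $a=TP_1$. Our points extend to sections in the smooth locus of the integral model of $Y$ \cite[III, \S3]{GZ}, and $\cF$ is lisse on that model. The class of $a$ in $H^2_c$ of the special fibre, with coefficients in $\cF(1)$, vanishes. Indeed, the geometric $H^1_c$ has negative weights. For $k>2$ the geometric $H^2_c$ is zero, since the monodromy on each component is open in ${\rm SL}_2$. For $k=2$ the cycle $a$ has degree zero and lies on one component.

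By proper base change, $a$ is the residue of a class in $H^1(j_!\cF(1))$ on the complement of its closure in the proper model. \'Etale locally near $x$, this class is $a_x$ times the Kummer class of an equation of $x$. The local height is obtained by restricting it to the second cycle $b'$ and applying $\ell_v$ \cite[II.2.16]{Nek95}. Thus
\[
h_v(a,b')=-\frac{\log_p\mathbf Nv}2\sum_{x,y}\ \sum_{\gamma:\bar x\simeq\bar y}\len(\gamma)\,\langle a_x,\gamma^*b'_y\rangle .
\]
Here $\len$ is the length of the locus over which a homomorphism lifts, measured by the valuation $v$.

The scheme of isogenies of given degree out of an elliptic curve is finite flat \cite[6.8]{KM}. So for $T_mP_1$ and $T_{p^\nu}P_\cA$ the double sum equals $\sum_\phi\len(\phi)\langle c_{x_1},\phi^*c_{x_\cA}\rangle$, where $\phi:\bar x_1\to\bar x_\cA$ runs over the isogenies of degree $m'=mp^\nu$.

Such $\phi$ exist only if $\ell$ does not split in $K$. Then $\phi=\phi_++\phi_-$, with $\phi_+$ linear and $\phi_-$ antilinear over $K$, and $\deg\phi_-=nN/D$ for an integer $0<n\le m'D/N$. The vector $c_x$ is a multiple of $(u_1u_2)^\rho$, where $u_1,u_2$ is a $K$-eigenbasis of $H^1$. Expanding $\phi^*(u_1u_2)^\rho$ gives
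\[
\langle c_{x_1},\phi^*c_{x_\cA}\rangle=\langle c_x,c_x\rangle\,R_0(\deg\phi_-,\deg\phi_+).
\]
Gross and Zagier count the $\phi$ one $n$ at a time \cite[III, \S\S7, 9 and IV, \S4]{GZ}. Their result is
\[
\frac12\sum_{v\mid\ell}\deg v\sum_{\deg\phi_-=nN/D}\len(\phi)=-2u^2\,r_\cA(m'D-nN)\sum_{d\mid n}\epsilon_\cA(n,d)\ord_\ell d .
\]
(The count does not involve the cusps and is the same for $N=1$, where $r_\cA(0)=1/2u$ accounts for $\phi_+=0$.) Multiply by $-\log_p\ell$, sum over $\ell\neq p$, and use $\log_pp=0$ and \eqref{eq:norm}.
\end{proof}

\subsection{Local heights above $p$}
Let $S\subset Y(\overline\QQ_p)$ be a finite set of points with good reduction. The de Rham groups below come from potentially semistable Galois representations. With our branch of the logarithm, they are therefore functorially graded by Frobenius weights. The weights of $H^1(Y-S,\cH)$ are at least $k-1$, and the part of weight $k-1$ is $\DD$. Let $\pr$ be the projection onto it.

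Suppose $k>2$, and let $y\notin S$ have good reduction. There is an exact sequence
\[
0\longrightarrow\cH_y\longrightarrow H^1(Y-S\text{ rel }y,\cH)\longrightarrow H^1(Y-S,\cH)\longrightarrow0 .
\]
The middle term is the space of pairs $(\omega,s)$, with $\omega$ an $\cH$-valued $1$-form on $Y-S$ and $s\in\cH_y$, modulo the pairs $(\nabla A,A(y))$. Since $\cH_y$ has weight $k-2$, the grading splits the sequence. We write the splitting as $\omega\mapsto(\omega,I(\omega)(y))$. For $k=2$, we let $I(\omega)$ be the Coleman primitive vanishing at $\infty$ (we need only forms regular there).

The following lemma is an instance of the horizontality of Hyodo--Kato structures studied in \cite{CI,Vol}.

\begin{lemma}\label{lem:disc}
On a residue disc of good reduction with parameter $z$, the function $I(\omega)$ is the sum of an analytic section on the disc minus $S$ and of terms $s_x\log_p(z-z(x))$, where $x\in S$ lies in the disc and $s_x$ is horizontal. Moreover $\nabla I(\omega)=\omega$.
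\end{lemma}

\begin{proof}
For $k=2$ this holds by construction, so let $k>2$. By partial fractions on the affine curve $Y$, we may assume $S=\{x\}$. As $y$ varies, the relative cohomology groups form a bundle with Gauss--Manin connection $\nabla(\omega,s)=(0,\nabla s-\omega)$. It suffices to show that the weight splitting over the disc is given by horizontal sections which are analytic after adjoining $\log_p(z-z(x))$.

Let $B=W_0[[z_1,z_2]]$ be the completed local ring of the smooth model of $Y\times Y$ at the reduction of $(x,y)$, where $W_0$ is a large unramified extension of $\ZZ_p$. If $x$ lies in the disc, give $B$ the log structure defined by $\delta=z_2-z_1$. Otherwise give it the trivial one and put $\delta=1$.

Consider the Kuga--Sato scheme over $B$, with the additional log structure defined by the cuspidal fibres and by the fibre above the first tautological point. The inclusion of the fibre above the second tautological point is a morphism of proper log smooth $B$-schemes of Cartier type. Let $\mathcal N$ be Scholl's summand of $H^{k-1}$ of the mapping fibre of their log-crystalline complexes, with $p$ inverted.

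This $\mathcal N$ is our bundle, now equipped with a horizontal Frobenius. It is an iterated extension of the two pull-backs of $\cH$ and of the constant module $H^1(Y,\cH)$. Hence it is locally free and commutes with base change. These three connections are trivial on the open bidisc. So after adjoining $\log\delta$, the module $\mathcal N$ has a full space $\mathcal N^\nabla$ of horizontal sections there. Frobenius acts on $\mathcal N^\nabla$, independently of the lift used on $B$.

Let $(x,y)$ be defined over a $p$-adic field with uniformizer $\varpi$ and Witt ring $W_0$. Lift this point, through $T\mapsto\varpi$, to a map $B\to W_0[[T]]$ sending $\delta$ to a power of $T$ times a unit. Pull $\mathcal N$ back to the divided power envelope. The Hyodo--Kato isomorphism \cite[\S5]{HK} is the value at $T=\varpi$ of the unique Frobenius-equivariant section of the projection to the fibre at $T=0$.

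Setting $\log T=0$ in the horizontal sections gives such a section. Hence the Hyodo--Kato isomorphism is the evaluation of $\mathcal N^\nabla$ at $(x,y)$, for the branch with $\log\varpi=0$. Changing the branch changes both maps by the same exponential of the monodromy. The semistable comparison theorem is functorial on the level of complexes \cite{Bei,NN}, so it identifies this Frobenius structure with the one defining $I$. The grading at every $y$ in the disc is therefore the value of a single grading of $\mathcal N^\nabla$.
\end{proof}

\begin{proposition}\label{prop:atp}
To a cycle $a$ over $\overline\QQ_p$, of degree zero if $k=2$, one can attach a form $g_a$ of weight $k$ with poles only on $|a|$ and with $\pr(g_a)\in W$, such that:
\begin{enumerate}
\item $a\mapsto g_a$ is linear and commutes with the $T_m$ for $(m,Np)=1$;
\item changing $W$ changes $g_a$ by a cusp form;
\item for cycles $a,b$ over $H$ with disjoint supports,
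\[
h_p(a,b)=\sum_{\iota:H\to\CC_p}\langle I(g_{\iota a}),\iota b\rangle .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $k=2$ this is Besser's comparison with the Coleman--Gross pairing \cite{Bes}. Let $k>2$, and let $E$ be the mixed extension, localized by $\iota$. Its de Rham module is graded, with pieces of weights $-2,-1,0$. There is a unique vector $(\gamma,w,1)\in\Fil^0$ with $w\in W$. We claim that the contribution of $\iota$ to $h_p$ is $\gamma$, up to a universal sign.

Let $E_2\subset E$ be the extension of $V$ by $\QQ_p(1)$. If $E$ is crystalline, then $(\gamma,w)$ represents, up to sign, the Bloch--Kato logarithm of $[E]\in H^1_{\rm f}(E_2)$. The height is defined by the section $w\mapsto(0,w)$ of $H^1_{\rm f}(E_2)\to H^1_{\rm f}(V)$ (\cite[4.7]{Nek93}, \cite[\S\S4, 6]{Bes}), so the claim holds. A general $E$ differs from a crystalline one by a Kummer class, and this changes both sides by the logarithm of that class.

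Now compute with the filtered de Rham complex of the affine curve $X_0(N)-|a|$, with log poles at the cusps. Our vector is represented by $(\omega,(s_y)_{y\in|b|})$, with $\omega$ valued in $\Fil^\rho\cH$ and $s_y\in\Fil^r\cH_y$. By Kodaira--Spencer there is a unique section $A$ of $\Fil^r\cH$ such that $g_a=\omega-\nabla A$ is valued in $\Fil^{2\rho}\cH$. The form $g_a$ depends only on the class $(w,1)$ in the Hodge filtration of $H^1(Y-|a|,\cH)$, and it does so functorially. This gives (1), (2) and $\pr(g_a)=w$.

Since $\Fil^r\cH_y$ is orthogonal to $c_y$, we get $\gamma=-\langle I(g_a),b\rangle$. The universal sign is read off from the case of constant coefficients.
\end{proof}

The same description of the Bloch--Kato logarithm shows that $\langle I(f),b\rangle$ is, up to sign, $\log$ of the Abel--Jacobi class of $b$ (compare \cite[\S3]{BDP}). In particular,
\begin{equation}\label{eq:If}
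\langle I(f),T_{p^\nu}b\rangle=a_{p^\nu}(f)\,\langle I(f),b\rangle .
\end{equation}
For related work on $p$-adically uniformized Shimura curves, see \cite{BH}.

\subsection{The local height along a $p$-power Hecke orbit}

\begin{proposition}\label{prop:key}
Let $S$ be a finite set of points with CM by orders in $K$ of conductor prime to $p$. Let $b$ be a cycle supported on such points, none of which is joined to a point of $S$ by an isogeny of degree $p^\nu$, $\nu\ge0$. Fix $n\geq0$, and let $g$ range over the forms of weight $k$ with poles of order at most $n$ on $S$ and no other poles.
\begin{enumerate}
\item The projection $e_\lambda g$ is defined, lies in $e_\lambda M_k^\dagger$, and commutes with the $T_m$ for $(m,Np)=1$. One has $\cl(e_\lambda g)=e_\lambda\pr(g)$.
\item The series $J_g(Z)=\sum_\nu\langle I(g),T_{p^\nu}b\rangle Z^\nu$ is meromorphic on $\CC_p$. There is a linear form $\mathcal B_b$ on $e_\lambda M_k^\dagger$ such that
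\[
\res_\lambda\bigl(Z^{-i}J_g(Z)\bigr)=\mathcal B_b(U^ie_\lambda g)\qquad\text{for all $g$ and all }i\ge0 .
\]
\item $\mathcal B_b(f^\lambda)=\langle I(f),b\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: forms.} If $p$ does not split, $S$ is supersingular. Choose $\varepsilon$ so that $\mathcal W_\varepsilon$ misses $S$, and put $\mathcal M=H^0(\mathcal W_\varepsilon,\underline\omega^k)$.

If $p$ splits, the points of $S$ and of $|b|$ are canonical lifts. Enlarge $S$ to its finite orbit under division by the canonical subgroup, and put $\mathcal M=H^0(\mathcal W_\varepsilon,\underline\omega^k(nS))$. Division by the canonical subgroup is \'etale at $S$, so $U$ preserves $\mathcal M$.

In both cases $U$ improves overconvergence, so it is compact on $\mathcal M$. In the split case, a power $U^\nu$ acts on the polar parts at $x\in S$ through an endomorphism $\varpi$ of $x$ of degree $p^\nu$. This acts on $\underline\omega_x^{k-2}$ by $\varpi^{k-2}$, and on the cotangent line by $(\varpi/\bar\varpi)^{\pm1}$. So the eigenvalues of $U$ on polar parts have complex absolute value $p^{r-1}\ne|\lambda|$. Therefore $e_\lambda\mathcal M=e_\lambda M_k^\dagger$. The $T_m$ are continuous maps between spaces of this kind and commute with $U$, hence with $e_\lambda$.

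Restriction from $H^1(Y-S,\cH)$ to the rigid cohomology of \S\ref{ss:oc} preserves weights. Indeed, by partial fractions it suffices to treat a single point $x$. Then $(Y,x)$ has good reduction, and the Frobenius is that of rigid cohomology. The class map on $\mathcal M$ commutes with $U$, so (1) follows.

\emph{Step 2: primitives.} Let $\mathcal D$ be the part of Hodge height less than $\varepsilon$ in the residue discs of the Frobenius orbit of the reduction of $|b|$. If $p$ splits, $\mathcal D$ is a finite union of open discs. They miss $S$ by hypothesis, since each contains only one canonical lift. Otherwise $\mathcal D$ is a finite union of open annuli.

Let $\mathcal G$ be the space of pairs $(g,G)$, where $g\in\mathcal M$ and $G$ is a section of $\cH$ on $\mathcal D$ with $\nabla G=g$. We require $G$ to be analytic on each disc, and analytic up to a horizontal multiple of $\log_pz$ on each annulus. Termwise integration in a horizontal basis gives an exact sequence
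\[
0\longrightarrow\cH(\mathcal D)^\nabla\longrightarrow\mathcal G\longrightarrow\mathcal M\longrightarrow0
\]
with finite-dimensional kernel. We norm $\mathcal G$ using $\|g\|$ and the value of $G$ at one point of each component. Termwise integration also shows that evaluation at any point of $\mathcal D$ is continuous.

Each non-canonical isogeny out of a point of $\mathcal D$ lands in $\mathcal D$ and reduces to the Verschiebung. So $U$ acts on a horizontal section $s$ as $p\operatorname{Ver}^*$. It sends $s\log_pz$ to $\operatorname{Ver}^*(s)$ times the logarithm of a unit on an annulus, and such a logarithm is analytic up to a multiple of $\log_pz$. Thus $U$ acts continuously on $\mathcal G$. It is compact there, because it is compact on $\mathcal M$.

The eigenvalues of $p\operatorname{Ver}^*$ have complex absolute value $p^r\ne|\lambda|$. Hence
\begin{equation}\label{eq:G}
e_\lambda\mathcal G\xrightarrow{\ \sim\ }e_\lambda M_k^\dagger .
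\end{equation}
By Lemma~\ref{lem:disc}, $\tilde g=(g,I(g))$ belongs to $\mathcal G$.

\emph{Step 3: the Hecke orbit.} Put $X=p^\rho Z$. We claim that
\begin{equation}\label{eq:J}
J_g(Z)=A_g(Z)+\sum_jA_j(Z)\,\bigl\langle(1-UZ)^{-1}\tilde g,\,b_j\bigr\rangle .
\end{equation}
Here the sum is finite, the $b_j$ are cycles on $\mathcal D$, and $A_g,A_j$ are rational functions with poles only where $X$ is a root of unity. Neither $A_j$ nor $b_j$ depends on $g$.

If $p$ splits, then $\sum T_{p^\nu}Z^\nu=(1-\mathsf FZ)^{-1}(1-UZ)^{-1}$ on $\mathcal D$. The transpose of $p^{-\rho}\mathsf F$ permutes the finitely many cycles $c_y[y]$ with $y\in\mathcal D$ a canonical lift. This gives \eqref{eq:J}.

If $p$ does not split, write $\sum T_{p^\nu}Z^\nu=(1-X^2)^{-1}\sum T^{\rm cyc}_{p^\nu}Z^\nu$, where $T^{\rm cyc}$ is the sum over cyclic isogenies. These are the chains of $p$-isogenies without backtracking. We use \cite[Thm.~3.10.7]{Kat}. A step in such a chain either multiplies the Hodge height by $p$, or its dual has canonical kernel. The first alternative can persist only for boundedly many steps, since $|b|$ is supersingular. Once the second occurs, every later step is non-canonical and divides the Hodge height by $p$.

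So there is $\nu_0$ such that $b_0=T^{\rm cyc}_{p^{\nu_0}}b$ lies on $\mathcal D$ and
\[
\langle G,T^{\rm cyc}_{p^\nu}b\rangle=\langle U^{\nu-\nu_0}G,b_0\rangle\qquad(\nu\ge\nu_0).
\]
This gives \eqref{eq:J} again.

Since $\xi$ is not a root of unity, $A_g$ and the $A_j$ are regular at $1/\lambda$. By \eqref{eq:res} and \eqref{eq:G}, assertion (2) holds with $\mathcal B_b=\sum_j\langle A_j(U^{-1})\,\cdot\,,b_j\rangle$.

Finally, \eqref{eq:If} gives $J_f(Z)=\langle I(f),b\rangle f(1;Z)$. Hence $\mathcal B_b(U^ie_\lambda f)=\langle I(f),b\rangle\,a_1(U^ie_\lambda f)$, and (3) follows from \eqref{eq:stab}.
\end{proof}

\section{$p$-adic $L$-functions over $K$}

\subsection{The Rankin--Selberg kernel}

\begin{proposition}[Gross--Zagier]\label{prop:RS}
Let $t$ be admissible and put $\kappa=k+t$. Then $\Phi_t\in M_\kappa(\Gamma_0(N))$, and the coefficient in $\Phi_t$ of a newform $g$ of level $N$ is $-N^{-t}\binom{\kappa-2}{\rho}\Lambda(g,\chi)$.
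\end{proposition}

\begin{proof}
See \cite[IV, \S5]{GZ}; we recall the origin of the constant. Let
\[
E_t=\tfrac12L(\epsilon,-t)+\sum_{n\geq1}\sum_{d\mid n}\epsilon(d)d^tq^n .
\]
The trace computation of \cite[IV, \S\S2--3]{GZ} gives
\[
\Phi_t=(-1)^\rho\sum_\cA\chi(\cA)\operatorname{Tr}^{ND}_N[\theta_\cA,E_t(Nz)]_\rho ,
\]
where $[\ ,\ ]_\rho$ is the Rankin--Cohen bracket. The bracket is $\binom{\kappa-2}\rho$ times the holomorphic projection of the product of $\theta_\cA$ with the $\rho$-th Maass--Shimura derivative of $E_t(Nz)$. Rankin's unfolding \cite[IV, \S1]{GZ} then gives, for $4\mid t$,
\[
\langle\Phi_t,g\rangle=\binom{\kappa-2}{\rho}\frac{D^{t+1/2}\,\Gamma(\kappa-r)^2\,L(g_{/K},\chi,\kappa-r)}{2^{\kappa-1}(2\pi)^{2(\kappa-r)}} .
\]
Finally, $(ND)^s(2\pi)^{-2s}\Gamma(s)^2L(g_{/K},\chi,s)$ is odd under $s\mapsto\kappa-s$.
\end{proof}

\begin{lemma}\label{lem:euler}
Let $(m,NDp)=1$, and put $X=p^\rho Z$, $n_K=2[H:K]$ and
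\[
w_t(X)=\frac{1-p^tX^2}{\cV_\chi(X)\,\cV_\chi(p^tX)} .
\]
For admissible $t$, the difference $\Phi_t(m;Z)-w_t(X)\Phi_t^{[p]}(m;Z)$ is a rational function, with poles only where $X^{n_K}=1$ or $(p^tX)^{n_K}=1$. The difference $\dot\Phi(m;Z)-w_0(X)\dot\Phi^{[p]}(m;Z)$ is rational, with poles only where $X^{n_K}=1$.
\end{lemma}

\begin{proof}
The coefficient of $Z^\nu$ is a sum over the pairs $(n,l)$ with $nN+l=mp^\nu D$.

The pairs with $p^\nu\mid n$ are $p^\nu(n_0,l_0)$, for the finitely many solutions of $n_0N+l_0=mD$. For $\nu\geq1$, the quantities $r_\cA(p^\nu l_0)$ and $\dot\sigma_\cA(p^\nu n_0)$ are polynomial in $\nu$ on each class modulo $n_K$. The quantity $\sigma_{t,\cA}(p^\nu n_0)$ is a combination of $(\pm1)^\nu$ and $(\pm p^t)^\nu$. As $R_t$ is homogeneous of degree $\rho$, these pairs contribute a rational function of the stated kind.

In the remaining pairs, $j=\ord_pn<\nu$, so $\ord_pl=j$. Write $n=p^jn_0$. Write each ideal of norm $l$ as $\mathfrak c\mathfrak a_0$ with $\mathbf N\mathfrak c=p^j$. Then $(n_0,\mathfrak a_0)$ runs over the terms of $\Phi_t^{[p]}(m;Z)$ of positive degree in $Z$. For $d\mid n_0$ the definition gives $\epsilon_{[\mathfrak{ca}_0]}(n,d)=\epsilon_{[\mathfrak a_0]}(n_0,d)$, because $p\nmid D_2$ and $\chi_{D_1,D_2}(\mathfrak c)=\epsilon_{D_2}(p^j)$.

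If $p\nmid D$, replacing $d$ by $p^id$ multiplies this value by $\epsilon(p)^i$. If $p\mid D$, only $i=0$ and $i=j$ contribute, and by \eqref{eq:sym} they give the same value. Hence $\sigma_{t,[\mathfrak{ca}_0]}(n)=s_j(t)\,\sigma_{t,[\mathfrak a_0]}(n_0)$, where $s_0=1$ and, for $j\ge1$,
\[
s_j(t)=\sum_{i=0}^j(\epsilon(p)p^t)^i\quad(p\nmid D),\qquad s_j(t)=1+p^{jt}\quad(p\mid D).
\]
The same holds for $\dot\sigma$ with the factor $s_j(0)$, since $\log_pp=0$. In each of the three cases, summing geometric series gives $\sum_{\mathfrak c}\chi(\mathfrak c)s_j(t)X^j=w_t(X)$. The omitted constant term of $\Phi^{[p]}_t(m;Z)$ contributes a multiple of $w_t(X)$, whose poles are of the stated kind.
\end{proof}

\subsection{Variation in the weight}
Let $N'$ be the prime-to-$p$ part of $ND^2$. Let $\sA'$ be the analogue of $\sA$ in tame level $N'$, generated by $U$ and the $T_\ell$ with $\ell\nmid NDp$. It surjects onto $\sA$.

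\begin{proposition}\label{prop:K}
There is an analytic family $\Psi_t$ of overconvergent forms of weight $k+t$ and tame level $N'$, with $\Phi_t^{[p]}=t\Psi_t$ for admissible $t$, and $\Psi_0=\dot\Phi^{[p]}$. The $\cO$-linear map
\[
\cK:\sA'\to\cO,\qquad \cK(T)=2N^t\binom{k+t-2}{\rho}^{-1}a_1(Te_f\Psi_t),
\]
factors through $\sA$. For admissible $t$,
\begin{equation}\label{eq:K}
\cK(T)(t)=-\frac2t\sum_{g\in\mathcal C_t}T(g)\,\mathcal L(g,\chi).
\end{equation}
\end{proposition}

\begin{proof}
For $d$ prime to $p$, read $d^t$ as $\exp(t\log_pd)$. Sort the divisors $d$ according to $D_2$. This writes $E^{[p]}_{t,\cA}=\sum_{p\nmid n}\sigma_{t,\cA}(n)q^n$ as a combination, with analytic coefficients, of $p$-depleted Eisenstein families of weight $1+t$ and character $\epsilon$, evaluated at $|D_2|z$. So it is an overconvergent family \cite{Col97}. By \eqref{eq:Phi},
\[
\Phi_t^{[p]}=(-D)^{-\rho}\sum_\cA\chi(\cA)\,U_D\,[\theta_\cA,E^{[p]}_{t,\cA}(Nz)]_\rho .
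\]

Brackets preserve overconvergent families. To see this, take a level one form $E\equiv1\pmod p$ of weight $k_0$. Put $\vartheta=q\,d/dq$ and $y=\vartheta E/(k_0E)$. The operator $\partial=\vartheta-\kappa y$ in weight $\kappa$ preserves overconvergence and commutes with multiplication by $E^{t/k_0}$. By \cite[Prop.~1]{Zag}, a bracket is a universal polynomial in the weights and in the $\partial$-derivatives of its arguments and of the overconvergent form $\vartheta y-y^2$ of weight $4$.

By \eqref{eq:sym}, $\sigma_{0,\cA}(n)=0$ in every term of $\Phi_t^{[p]}$. So this family vanishes at $t=0$, and its derivative there is $\dot\Phi^{[p]}$.

Now let $t$ be admissible and let $\mu$ be close to $\lambda$. The error term in Lemma~\ref{lem:euler} is regular at $Z=1/\mu$, and $w_t(p^\rho Z)$ is regular and non-zero there. So \eqref{eq:res} gives
\[
a_1\bigl(T_mU^ie_\mu\Phi_t^{[p]}\bigr)=a_1\bigl(T_mU^i\,w_t(p^\rho/U)^{-1}e_\mu\Phi_t\bigr)\qquad((m,NDp)=1).
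\]
In weight $k+t$, the operator $Te_f$ is a linear combination of such $T_mU^ie_\mu$. The form $\Phi_t$ has level $N$, and $e_{\lambda_g}g=(1-p^{t+1}\xi_g^2)^{-1}g^{\lambda_g}$. So Proposition~\ref{prop:RS} gives \eqref{eq:K}. The right side of \eqref{eq:K} depends only on the image of $T$ in $\sA$, and the admissible $t$ accumulate at $0$. Hence $\cK$ factors through $\sA$.
\end{proof}

\subsection{Modular symbols and a factorization formula}\label{ss:symbols}
For a cusp form $g$, let $\phi_g$ be the symbol $\phi_g\{x\to y\}(P)=\int_x^yg(z)P(z)\,dz$. Let $\Xi$ be a symbol on $\Gamma_0(Np)$ with values in distributions on $\ZZ_p$. Let $\psi$ be a quadratic or trivial character of conductor $c\mid D$, with Gauss sum $\mathfrak g(\psi)$. Put
\[
L_p(\Xi,\psi,s)=\frac{i^{-r}}{\mathfrak g(\psi)}\sum_{n\bmod c}\psi(n)\int_{cz-n\in\ZZ_p^\times}\Bigl(z-\frac nc\Bigr)^{r-1}\langle cz-n\rangle^{s-r}\,d\Xi\Bigl\{\frac nc\to\infty\Bigr\}.
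\]
This depends on only one of the sign components $\Xi^\pm$, determined by $(-1)^r\psi(-1)$. Suppose that $\Xi$ is a $U$-eigensymbol lifting $\phi_{g^{\lambda_g}}$, with $g$ of weight $\kappa$. For $1\le j<\kappa$ and $j\equiv r\pmod{4(p-1)}$, the usual computation gives
\begin{equation}\label{eq:interp}
L_p(\Xi,\psi,j)=c^{j-r}\Bigl(1-\frac{\psi(p)p^{j-1}}{\lambda_g}\Bigr)\Bigl(1-\frac{\psi(p)p^{\kappa-1-j}}{\lambda_g}\Bigr)L^*(g,\psi,j).
\end{equation}

From now on, $\Xi\in\mathscr M^+\oplus\mathscr M^-$ is a family whose classical specialization at $t=0$ is $e_\lambda\phi_f$. Its components generate $\mathscr M^\pm$. We define
\[
L_{p,\eta}(f,\psi,s)=L_p(\tau_\eta\Xi|_{t=0},\psi,s).
\]
Since $\tau_\eta$ spans the socle, $\tau_\eta\Xi|_{t=0}$ is a non-zero eigensymbol which does not depend on the choice of $\Xi$. If $[\omega_f,\eta]=1$, it is the unique eigensymbol lifting $\phi_{f^\lambda}$, by Lemma~\ref{lem:tau}. We then write $L_{p,\lambda}$ for $L_{p,\eta}$.

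\begin{proposition}\label{prop:fact}
With $\psi_1,\psi_2,\chi$ as in Theorem~\ref{thm:B},
\[
\cK(\tau_\eta)(0)=\frac{(1-\psi_2(p)\xi)^2}{1-\xi^2}\cdot L'_{p,\eta}(f,\psi_1,r)\cdot\frac{\sqrt D\,L^*(f,\psi_2,r)}{2^{k-1}\langle f,f\rangle}.
\]
\end{proposition}

\begin{proof}
Put $\kappa=k+t$. The cup product and the kernel $(1+Npz_1z_2)^{\kappa-2}$ define Kim's pairing $\{\ ,\ \}:\mathscr M^+\times\mathscr M^-\to\cO$, for which $\sA$ is self-adjoint \cite[Ch.~9]{Bel21}. In integral weight it factors through classical symbols, where it is Poincar\'e duality twisted by the involution $W_{Np}$. Thus, for a newform $g$ of level $N$,
\[
\{\phi^+_{g^{\lambda_g}},\phi_g^-\}=C\,2^\kappa(Np)^{\kappa/2-1}\langle g^{\lambda_g},g|W_{Np}\rangle_{Np},
\]
where $C\ne0$ depends only on $\kappa$ modulo $4$. We have $g|W_{Np}=\pm p^{\kappa/2}g(pz)$, with the Atkin--Lehner sign of $g$, and
\[
\langle g,g(pz)\rangle_{Np}=p^{1-\kappa}a_p(g)\langle g,g\rangle,\qquad
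\langle g(pz),g(pz)\rangle_{Np}=p^{-\kappa}(p+1)\langle g,g\rangle .
\]
So the pairing equals $\pm C2^\kappa N^{\kappa/2-1}\lambda_g(1-p^t\xi_g^2)\langle g,g\rangle$. After rescaling it by a unit of $\sA$, we have
\begin{equation}\label{eq:kim}
\{\phi^+_{g^{\lambda_g}},e_{\lambda_g}\phi_g^-\}=2^{\kappa-1}(1-p^t\xi_g^2)\langle g,g\rangle
\end{equation}
for $g\in\mathcal C_t$, and also for $g=f$ and $t=0$.

Besides $\cK$, consider the following three functions of $T\in\sA$:
\[
\cK_1(T)=-\frac2tL_p(T\Xi,\psi_1,r),\quad \cK_2(T)=L_p(T\Xi,\psi_2,r),\quad \cK_3(T)=\{T\Xi^+,\Xi^-\}.
\]
For $g\in\mathcal C_t$, the twist $g\otimes\psi_1$ has root number $-1$. By \eqref{eq:interp}, $L_p(T\Xi,\psi_1,s)$ therefore vanishes on the line $s=r+t/2$. So $\cK_1$ takes values in $\cO$, and
\[
\cK_1(\tau_\eta)(0)=L'_{p,\eta}(f,\psi_1,r).
\]

By Proposition~\ref{prop:eig}(1), $\operatorname{Hom}_\cO(\sA,\cO)$ is free of rank one over $\sA$. Choose a generator $\mathcal J$ with $\mathcal J(\tau_\eta)(0)=1$, and write $\cK=\mathsf a\mathcal J$ and $\cK_i=\mathsf a_i\mathcal J$. Then $\mathsf a(f^\lambda)=\cK(\tau_\eta)(0)$, and likewise for the $\mathsf a_i$.

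Evaluate the four functionals at the idempotent of a point $g\in\mathcal C_t$. The $g$-component of $\Xi^\pm$ specializes to a multiple $C_g^\pm\phi^\pm_{g^{\lambda_g}}$. Since $\psi_1$ and $\psi_2$ have opposite parities, \eqref{eq:interp} and \eqref{eq:kim} give
\begin{align*}
\cK_1\cK_2&=-\tfrac2t\,C_g^+C_g^-\,\cV_\chi(\xi_g)\cV_\chi(p^t\xi_g)\,L^*(g,\psi_1,r)L^*(g,\psi_2,r),\\
\cK_3&=C_g^+C_g^-\,2^{\kappa-1}(1-p^t\xi_g^2)(1-p^{t+1}\xi_g^2)\langle g,g\rangle .
\end{align*}
Compare with \eqref{eq:K}, using $L(g_{/K},\chi,s)=L(g\otimes\psi_1,s)L(g\otimes\psi_2,s)$. The identity
\begin{equation}\label{eq:prod}
\mathsf a\,\mathsf a_3=\sqrt D\,\mathsf a_1\mathsf a_2
\end{equation}
holds at all these points, hence in $\sA$.

Let $\sA^{\rm cl}$ be the quotient of $\sA/t$ acting on classical symbols. Its socle is spanned by $\tau=\lambda^{-1}(U-\lambda')$. At $t=0$, both $\cK_2$ and $\cK_3$ factor through $\sA^{\rm cl}$. (For $\cK_2$, restricting the integral to units amounts to applying $1-\psi_2(p)p^{r-1}U^{-1}$.) By \eqref{eq:stab}, \eqref{eq:interp} and \eqref{eq:kim},
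\[
\cK_2(\tau)(0)=(1-\psi_2(p)\xi)^2L^*(f,\psi_2,r),\qquad
\cK_3(\tau)(0)=2^{k-1}(1-\xi^2)\langle f,f\rangle\ne0 .
\]
So $\cK_3|_{t=0}$ generates the dual of $\sA^{\rm cl}$. Hence $\mathsf a_2\equiv\mathsf b\,\mathsf a_3\pmod t$ for some $\mathsf b\in\sA$ with $\mathsf b(f^\lambda)=\cK_2(\tau)(0)/\cK_3(\tau)(0)$.

If $f^\lambda$ is not $\theta$-critical, then $\sA^{\rm cl}=\sA/t$ and $\mathsf a_3$ is a unit. If it is $\theta$-critical, then $\sA^{\rm cl}=\CC_p$, so $\mathsf a_3$ spans the socle of $\sA/t$. In that case $\mathsf a_3$ has valuation $e-1$ in the discrete valuation ring $\sA$, while $t$ has valuation $e$.

In both cases $t/\mathsf a_3$ lies in the maximal ideal. So $\mathsf a_2/\mathsf a_3$ belongs to $\sA$ and takes the value $\mathsf b(f^\lambda)$ at $f^\lambda$. Divide \eqref{eq:prod} by $\mathsf a_3$ and evaluate at $f^\lambda$.
\end{proof}

\section{Proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}

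\subsection{Proof of Theorem \ref{thm:C}}
By \eqref{eq:K}, the limit in the theorem exists and equals $\cK(\tau_\eta)(0)$.

Choose $\eta_0\in\DD_f$ with $[\omega_f,\eta_0]=1$, and choose $W$ with $f$-part spanned by $\eta_0$. Write $\eta=A\eta_0+B\omega_f$. Then
\[
[\omega_f,\eta]=A,\qquad[\eta_0,\eta]=-B .
\]

Since $(N,D)=1$, the form $f$ does not have CM by $K$. So there is an inert prime $q\nmid Np$ with $a_q(f)\ne0$. Pick a prime $\ell_0\nmid NDpq$, and let $T_*$ be the multiple of $T_q(T_{\ell_0}-1-\ell_0^{k-1})$ which fixes $f$.

By Chebotarev's theorem, there is $Q=\sum_iQ_iU^i$, with each $Q_i$ a polynomial in the $T_\ell$ for $\ell\nmid NDpq$, which has the following two properties. Its image in $\sA/t$ is $\tau_\eta$. On the $\lambda$-part of the overconvergent forms of weight $k$ and tame level $N'$, it kills every generalized eigenspace other than that of $f^\lambda$. The operator $T_*Q$ has the same two properties, because $\tau_\eta$ lies in the socle.

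Put $a=T_*P_1$ and $b=\sum\chi(\cA)P_\cA$. For each of the pairings $h=h_{W,H},\,h^{(p)},\,h_p$, we compute
\[
\mathbf R(h)=\res_\lambda\sum_i\sum_{\nu\ge0}h(Q_ia,T_{p^\nu}b)\,Z^{\nu-i}.
\]

\emph{The global height.} Decompose $V$ according to the newforms $g$ of level dividing $N$. By \eqref{eq:res}, the $g$-part contributes $a_1(Qe_\lambda g)$ times the height of the $g$-parts of $a$ and $b$. This coefficient is $0$ for $g\ne f$, and it is $A$ for $g=f$ by Lemma~\ref{lem:tau}. So
\[
\mathbf R(h_{W,H})=A\,h_{\eta_0,H}(P_1,b).
\]

\emph{The heights away from $p$.} Apply Proposition~\ref{prop:away} to each $T_*Q_i$, then Lemma~\ref{lem:euler} and \eqref{eq:res}. This gives
\begin{align*}
\mathbf R(h^{(p)})&=2u^2(4D)^\rho\binom{2\rho}{\rho}^{-1}a_1\bigl(T_*Q\,w_0(p^\rho/U)\,e_\lambda\Psi_0\bigr)\\
&=u^2(4D)^\rho\,w_0(\xi)\,\cK(\tau_\eta)(0).
\end{align*}
The second equality holds because $\cK$ factors through $\sA$ and $\tau_\eta$ lies in the socle.

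\emph{The heights above $p$.} For each $\iota$, write the $f$-part of $\pr(g_{\iota a})\in W$ as $\gamma_\iota\eta_0$. Replacing $\eta_0$ by $\eta_0+\omega_f$ replaces $g_{\iota a}$ by $g_{\iota a}+\gamma_\iota f$. So Proposition~\ref{prop:atp} gives
\[
h_{\omega_f,H}(P_1,b)=\sum_\iota\gamma_\iota\langle I(f),\iota b\rangle .
\]
Proposition~\ref{prop:key} applies to $\iota b$ and to the union $S$ of the supports of the cycles $\iota Q_ia$, because no integer exactly divisible by $q$ is the norm of an ideal. By its part (1) and Lemma~\ref{lem:tau},
\[
Qe_\lambda g_{\iota a}=[\gamma_\iota\eta_0,\eta]\,f^\lambda=-B\gamma_\iota f^\lambda .
\]
Parts (2) and (3) then give
\[
\mathbf R(h_p)=\sum_\iota\mathcal B_{\iota b}(Qe_\lambda g_{\iota a})=-B\,h_{\omega_f,H}(P_1,b).
\]

Since $h^{(p)}=h_{W,H}-h_p$, the three computations yield
\[
u^2(4D)^\rho\,w_0(\xi)\,\cK(\tau_\eta)(0)=A\,h_{\eta_0,H}(P_1,b)+B\,h_{\omega_f,H}(P_1,b)=h_{\eta,H}(P_1,b).
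\]
By Galois invariance of the height, the right side is $h_{\eta,K}(z_\chi,z_{\chi^{-1}})$. As $w_0(\xi)=(1-\xi^2)/\cV_\chi(\xi)^2$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:B}}
For the genus character $\chi$ we have $\cV_\chi(X)=(1-\psi_1(p)X)(1-\psi_2(p)X)$. Compare Theorem~\ref{thm:C} with Proposition~\ref{prop:fact}, and cancel the non-zero factor $(1-\psi_2(p)\xi)^2/(1-\xi^2)$. This gives the formula.

Every element of $\operatorname{Gal}(H/\QQ)$ multiplies $z_\chi$ by a sign. (Complex conjugation acts on Heegner cycles as $W_N$, up to sign and translation by an ideal class.) So \eqref{eq:loglog} gives $h_{\omega_f,K}(z_\chi,z_\chi)=2(\log z_\chi)^2$. \qed

\subsection{Proof of Theorem \ref{thm:A}}
Take $\{\psi_1,\psi_2\}=\{1,\epsilon\}$ and $[\omega_f,\eta]=1$. By \eqref{eq:interp},
\[
L_{p,\lambda}(f,\psi_1,r)=0,\qquad L_{p,\lambda}(f,\psi_2,r)=(1-\psi_2(p)\xi)^2L^*(f,\psi_2,r).
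\]
Multiply the formula of Theorem~\ref{thm:B} by $(1-\psi_2(p)\xi)^2$. \qed

\section{Applications}

\subsection{Proof of Corollary \ref{cor:D}}
The normalization gives $\eta_\alpha-\eta_\beta=[\eta_\alpha,\eta_\beta]\,\omega_f$. Hence
\[
h_{\alpha,K}(z_f,z_f)-h_{\beta,K}(z_f,z_f)=2[\eta_\alpha,\eta_\beta](\log z_f)^2 .
\]
Apply Theorem~\ref{thm:B} with $\psi_1=1$ to $\eta_\alpha$ and to $\eta_\beta$, divide each formula by its Euler factor, and subtract. \qed

\subsection{Non-vanishing of Heegner cycles}
Suppose that $f$ has root number $-1$ and that $L(f\otimes\epsilon,r)\ne0$. By Theorem~\ref{thm:B}, if either $p$-adic $L$-function of $f$ has a simple zero at $s=r$, then $z_f\neq0$. If $f^\lambda$ is $\theta$-critical, then Bella\"iche's function has non-zero derivative at $s=r$ if and only if $z_f$ has non-zero localization above $p$.

\begin{thebibliography}{Nek95}

\bibitem[AKS]{AKS} T. Adachi, Y. Katagiri, R. Shii, \emph{A difference formula of $p$-adic height pairings via the Bloch--Kato logarithm map}, arXiv:2609.35626.
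\bibitem[Bei]{Bei} A. Beilinson, \emph{On the crystalline period map}, Camb. J. Math. 1 (2013).
\bibitem[Bel12]{Bel12} J. Bella\"iche, \emph{Critical $p$-adic $L$-functions}, Invent. Math. 189 (2012).
\bibitem[Bel21]{Bel21} J. Bella\"iche, \emph{The Eigenbook}, Birkh\"auser, 2021.
\bibitem[BDP]{BDP} M. Bertolini, H. Darmon, K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).
\bibitem[Bes]{Bes} A. Besser, \emph{The $p$-adic height pairings of Coleman--Gross and of Nekov\'a\v r}, CRM Proc. Lecture Notes 36 (2004).
\bibitem[BH]{BH} P. Bordignon, H. Hassan, \emph{$p$-adic higher Green functions and heights on Shimura curves}, arXiv:2612.06009.
\bibitem[BN]{BN} K. B\"uy\"ukboduk, P. Neamti, \emph{A proof of $p$-adic Gross--Zagier theorem via BDP formula}, arXiv:2604.13854.
\bibitem[BPS]{BPS} K. B\"uy\"ukboduk, R. Pollack, S. Sasaki, \emph{$p$-adic Gross--Zagier formula at critical slope and a conjecture of Perrin-Riou}, arXiv:1811.08216.
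\bibitem[Col96]{Col96} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996).
\bibitem[Col97]{Col97} R. Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. 127 (1997).
\bibitem[CI]{CI} R. Coleman, A. Iovita, \emph{Hidden structures on semistable curves}, Ast\'erisque 331 (2010).
\bibitem[DPV]{DPV} H. Darmon, A. Pozzi, J. Vonk, \emph{Diagonal restrictions of $p$-adic Eisenstein families}, Math. Ann. 379 (2021).
\bibitem[Dis22]{Dis22} D. Disegni, \emph{The universal $p$-adic Gross--Zagier formula}, Invent. Math. 230 (2022).
\bibitem[Dis23]{Dis23} D. Disegni, \emph{The $p$-adic Gross--Zagier formula on Shimura curves, II: nonsplit primes}, J. Inst. Math. Jussieu 22 (2023).
\bibitem[GS]{GS} R. Greenberg, G. Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).
\bibitem[GZ]{GZ} B. Gross, D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).
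\bibitem[HK]{HK} O. Hyodo, K. Kato, \emph{Semi-stable reduction and crystalline cohomology with logarithmic poles}, Ast\'erisque 223 (1994).
\bibitem[Kat]{Kat} N. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350 (1973).
\bibitem[KM]{KM} N. Katz, B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton, 1985.
\bibitem[Kob]{Kob} S. Kobayashi, \emph{The $p$-adic Gross--Zagier formula for elliptic curves at supersingular primes}, Invent. Math. 191 (2013); \emph{The $p$-adic height pairing on abelian varieties at non-ordinary primes}, in Iwasawa Theory 2012, Springer, 2014.
\bibitem[Loe]{Loe} D. Loeffler, \emph{A note on $p$-adic Rankin--Selberg $L$-functions}, Canad. Math. Bull. 61 (2018).
\bibitem[LVW]{LVW} M. Longo, S. Vigni, S. Wang, \emph{A generalized Rubin formula for Hecke characters}, arXiv:2501.03673.
\bibitem[Nek93]{Nek93} J. Nekov\'a\v r, \emph{On $p$-adic height pairings}, Progr. Math. 108 (1993).
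\bibitem[Nek95]{Nek95} J. Nekov\'a\v r, \emph{On the $p$-adic height of Heegner cycles}, Math. Ann. 302 (1995).
\bibitem[NN]{NN} J. Nekov\'a\v r, W. Nizio\l, \emph{Syntomic cohomology and $p$-adic regulators for varieties over $p$-adic fields}, Algebra Number Theory 10 (2016).
\bibitem[NT]{NT} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[PR87]{PR87} B. Perrin-Riou, \emph{Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques}, Invent. Math. 89 (1987).
\bibitem[PR93]{PR93} B. Perrin-Riou, \emph{Fonctions $L$ $p$-adiques d'une courbe elliptique et points rationnels}, Ann. Inst. Fourier 43 (1993).
\bibitem[PS]{PS} R. Pollack, G. Stevens, \emph{Overconvergent modular symbols and $p$-adic $L$-functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
\bibitem[Rub]{Rub} K. Rubin, \emph{$p$-adic $L$-functions and rational points on elliptic curves with complex multiplication}, Invent. Math. 107 (1992).
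\bibitem[Ser]{Ser} J.-P. Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES 12 (1962).
\bibitem[Vol]{Vol} V. Vologodsky, \emph{Hodge structure on the fundamental group and its application to $p$-adic integration}, Mosc. Math. J. 3 (2003).
\bibitem[Zag]{Zag} D. Zagier, \emph{Modular forms and differential operators}, Proc. Indian Acad. Sci. Math. Sci. 104 (1994).

\end{thebibliography}

\end{document}
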